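\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kj}{\mathrm{KJ}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Exotic Slice Disks Modulo Local Knotting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every slice knot with nontrivial Alexander polynomial bounds infinitely many smooth disks in the $4$-ball that are topologically isotopic rel boundary, but whose exteriors remain pairwise non-diffeomorphic after any local knots are added. These disks can be chosen to share the relative Khovanov-Jacobsson class of any given slice disk. We distinguish them by real Seiberg-Witten degrees of irregular $60$-fold covers, to which a local knot can only contribute a $30$th power.
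\end{abstract}

\maketitle

\section{Introduction}

A slice disk can always be altered by \emph{local knotting}, that is, by connected sum with a knotted $2$-sphere. This says nothing about the boundary knot, so slice disks are usually counted modulo local knotting and smooth isotopy rel boundary. We write $\mathcal D(K)$ for the resulting set of classes of slice disks for $K$. Miller and Powell \cite{MP} asked whether one can determine $|\mathcal D(K)|$, or at least whether it is finite, for some nontrivial $K$. Classes have been told apart by Alexander modules \cite{MP,CP} and by knot Floer homology \cite{JZ}. Meier and Zupan \cite{MZ} found infinitely many ribbon disks for certain generalized square knots. Sundberg and Swann \cite{SS} introduced the relative Khovanov-Jacobsson class $\kj_\Sigma$, showed that it is defined on $\mathcal D(K)$, and used it to distinguish the two standard disks for $9_{46}$.

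The subtlest differences are those between \emph{exotic} disks, which are topologically but not smoothly isotopic. Examples are due to Akbulut \cite{Akb} and Hayden \cite{Hay}, and Hayden and Sundberg \cite{HS} showed that Khovanov homology can detect them. Floer theory has supplied many more \cite{DMS,GHKP,DMT}. In these works the knot is built for the purpose, and finitely many disks are distinguished for each knot. Infinite exotic families are known in positive genus \cite{JMZ}.

In this paper, we show that exotic disks occur in infinite families for a very general class of knots, and that local knotting does not account for them. Call a slice disk $\Sigma$ for $K$ \emph{peripherally cyclic} if the image of $\pi_1(S^3\setminus K)$ in $\pi_1(B^4\setminus\Sigma)$ is cyclic. If the Alexander polynomial $\Delta_K$ is nontrivial, then no slice disk for $K$ is peripherally cyclic (Lemma \ref{alex}).

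\begin{theorem}\label{main}
Let $\Sigma$ be a smooth slice disk for a knot $K$. Suppose that $\Delta_K\neq1$ or, more generally, that $\Sigma$ is not peripherally cyclic. Then $K$ bounds smooth disks $D_1,D_2,\dots$ in the standard $4$-ball such that:
\begin{itemize}
\item[(a)] the $D_i$ are all topologically isotopic rel boundary;
\item[(b)] for $i\neq j$ and any smooth $2$-knots $S,S'$, the exteriors of $D_i\#S$ and $D_j\#S'$ are not diffeomorphic;
\item[(c)] $\kj_{D_i}=\kj_\Sigma$ for all $i$.
\end{itemize}
\end{theorem}

So for $6_1$, for $9_{46}$, and for every other slice knot with $\Delta_K\neq1$, the set $\mathcal D(K)$ is infinite even within a single topological isotopy class. The theorem also applies to $J\#{-J}$ for every nontrivial knot $J$. Some hypothesis is needed, because $\mathcal D(K)$ is a point when $K$ is the unknot. We do not settle the case of a nontrivial knot all of whose slice disks are peripherally cyclic, if such a knot exists. Our disks are not ribbon, and we do not claim that they are topologically isotopic to $\Sigma$ itself.

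The construction builds on Miyazawa's exotic projective planes \cite{Miy}. He finds $2$-knots that have nontrivial real Seiberg-Witten degree, but whose groups become cyclic when the meridian is given order two. For an orientable surface we use order four, and we find the required torsion in the group of a twist-spun knot. Tying knots along torsion elements goes back to Gonz\'alez-Acu\~na and Montesinos \cite{GM}, and producing new $2$-knots by changing the meridian goes back to Plotnick \cite{Plo}. The gauge theory is taken from \cite{Miy,MPT,Bar,KPT}. The main difficulty is that these invariants, unlike $\kj$, are sensitive to local knots. We overcome it by evaluating them on a cover that is forced to contain thirty identical pieces coming from any local knot.

Section \ref{background} reviews circle sums and the real degree. In Section \ref{construct} we construct the disks and show that they are topologically isotopic. In Section \ref{calculate} we calculate their invariants. The paper ends in Section \ref{obstruct} with the proof of Theorem \ref{main} and its consequences for $9_{46}$.

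\section{Background on Circle Sums and the Real Degree}\label{background}

This section fixes notation and collects the results that we quote. Unless we say otherwise, manifolds and surfaces are smooth, and $4$-manifolds are compact, connected and oriented. Homotopic collections of loops in a $4$-manifold are isotopic, so we name loops by elements of the fundamental group. We write $\nu(\cdot)$ for a tubular neighborhood.

\subsection{Circle Sums and Infection}

Let $\gamma_i$ be a loop in the interior of a $4$-manifold $N_i$, for $i=1,2$. A \emph{circle sum} $N_1\#_{\gamma_1=\gamma_2}N_2$ is formed by deleting the $\nu(\gamma_i)$ and gluing along the new boundaries. The gluing map is an orientation-reversing isomorphism of sphere bundles that matches the directions of the loops. We call the resulting copy of $S^1\times S^2$ the \emph{neck}. There are two gluings up to isotopy, and our statements about circle sums hold for both.

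The fundamental group of the sum is the pushout of $\pi_1N_1\leftarrow\Z\to\pi_1N_2$. If $N_2$ is a homology $S^1\times S^3$ and $\gamma_2$ generates its first homology, then the sum has the homology of $N_1$. This holds over $\Z$ and over $\Q$.

For a $2$-knot $S\subset S^4$, let $E(S)$ be its exterior and let $X(S)=E(S)\cup(S^1\times B^3)$ be the result of surgery on $S$. This is a homology $S^1\times S^3$, and we call the core of $S^1\times B^3$ its \emph{meridian}.

Let $\Sigma$ be a surface in $B^4$ or $S^4$ and let $\gamma$ be a loop in the interior of its complement. Choose an embedded disk bounded by $\gamma$ and transverse to $\Sigma$, and let $B_\gamma$ be a thin $4$-ball neighborhood of this disk. Replace $\nu(\gamma)$ by $E(S)$. For at least one gluing, this turns $B_\gamma$ into $B_\gamma\#S^4$, which we identify with $B_\gamma$ rel boundary. Then $\Sigma$ becomes a new surface in the same ambient manifold, with the same boundary. We call it the \emph{infection} of $\Sigma$ along $\gamma$ by $S$. Its exterior is a circle sum of the exterior of $\Sigma$ with $X(S)$.

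We write $W(\Sigma)$ for the exterior of a slice disk $\Sigma$. The exterior $W(\Sigma\#S)$ is a circle sum of $W(\Sigma)$ and $X(S)$ along meridians. The double of $W(\Sigma)$ is a homology $S^1\times S^3$.

\subsection{The Real Degree}

A \emph{real spin structure} $\rr$ on $N$ consists of a connected double cover $\widetilde N\to N$ and a spin structure on $\widetilde N$ to which the deck transformation lifts with square $-1$. A loop in $N$ is \emph{odd} if it does not lift to a loop in $\widetilde N$. We call $\rr$ \emph{acyclic} if the $(-1)$-eigenspace of the deck transformation on $H_*(\widetilde N;\R)$ is zero.

A spin structure on $N$ and a surjection $\chi\colon\pi_1N\to\Z/4$ determine a real spin structure. Take the double cover given by $\chi\bmod2$, and twist the pulled-back spin structure by the real line bundle associated to $\chi/2$. The deck transformation lifts to this line bundle with square $-1$.

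Suppose that $N$ is closed and $\rr$ is acyclic. The signature of $\widetilde N$ equals both $\sigma(N)$ and $2\sigma(N)$, so it vanishes. The lift of the deck transformation, composed with the quaternionic structure $j$, is an antilinear involution on spinors. The invariant part of the Seiberg-Witten map then has index zero. The absolute value of its mapping degree is the \emph{real degree} $\deg(N,\rr)$ \cite{Miy,Bar,MPT}. It is invariant under orientation-preserving diffeomorphisms of $(N,\rr)$. It is always odd, hence nonzero, and it equals $1$ if $N$ has a metric of positive scalar curvature \cite[Propositions 1.3 and 1.9]{Bar}.

\begin{lemma}\label{unique}
Let $X$ be a $\Z/2$-homology $S^1\times S^3$. Then so is its connected double cover $X^{(2)}$. Moreover, $X$ has a unique real spin structure, and this structure is acyclic.
\end{lemma}

\begin{proof}
The first claim follows from the Gysin sequence. Both $X$ and $X^{(2)}$ then have the rational homology of $S^1\times S^3$, which gives acyclicity. Since $H^2(X;\Z/2)=0$, the manifold $X$ is spin and $H_1(X)$ is the sum of $\Z$ and a group of odd order. There are two spin structures on $X^{(2)}$. One is pulled back from $X$, so its lifts have square $+1$. The other is the one given by a surjection $\pi_1X\to\Z/4$.
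\end{proof}

For such $X$ we write simply $\deg X$.

\begin{proposition}\label{sum}
Let $N=N_1\#_{\gamma_1=\gamma_2}N_2$ be closed. Acyclic real spin structures $\rr$ on $N$ for which the circle of the neck is odd correspond to pairs of acyclic real spin structures $\rr_i$ on $N_i$ for which $\gamma_i$ is odd. Under this correspondence,
\[\deg(N,\rr)=\deg(N_1,\rr_1)\deg(N_2,\rr_2).\]
\end{proposition}

\begin{proof}
Each of $S^1\times S^2$ and $S^1\times B^3$ has exactly one real spin structure, and it is acyclic. As the double cover of the neck is connected, real spin structures can therefore be cut, filled in and glued in a unique way. Acyclicity is preserved by Mayer-Vietoris.

The formula is a case of Miyazawa's gluing theorem \cite[Theorem 2.12]{Miy}. That theorem concerns a closed $4$-manifold with involution, cut in two along an invariant hypersurface. Suppose that the manifold, the pieces and the hypersurface are connected and have no anti-invariant first cohomology. Then the real Bauer-Furuta invariant is the duality pairing of the two relative invariants.

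Our hypersurface is $S^1\times S^2$ with the involution $(z,x)\mapsto(-z,x)$. It has an invariant metric of positive scalar curvature, and its real Floer spectrum is $S^0$. This case is treated in \cite[Section 5]{MPT}. The double cover of $N_i\setminus\nu(\gamma_i)$ has signature zero and no anti-invariant homology. Its relative invariant is thus a stable map $S^0\to S^0$. If $e_i$ is the absolute degree of this map, then $\deg(N,\rr)=e_1e_2$. Since $\deg(S^1\times S^3)=1$, the same formula shows that the piece $S^1\times B^3$ contributes $1$. Applying it once more, to $N_i$, gives $e_i=\deg(N_i,\rr_i)$.
\end{proof}

Miyazawa, Park and Taniguchi \cite[Theorem 1.8 and Section 5]{MPT} proved that $\deg X(S)$ equals Miyazawa's invariant $|\deg(S)|$ of the $2$-knot $S$. With this identification, the two calculations that we need read as follows. Here $P_+\subset S^4$ is the standard projective plane with normal Euler number $2$, and $Y(2,3,r)$ is a Brieskorn sphere.

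\begin{theorem}\label{quoted}\leavevmode
\begin{itemize}
\item[(a)] \textnormal{\cite[Theorem 1.9]{Miy}} Let $S$ be a $2$-knot whose branched double cover is a homology sphere. If $(S^4,P_+\#S)\cong(S^4,P_+)$, then $\deg X(S)=1$.
\item[(b)] \textnormal{\cite{Miy,KPT}} The mapping torus of the Montesinos involution on $Y(2,3,12n-1)$ has real degree $4n-1$.
\end{itemize}
\end{theorem}

Part (a) holds because Miyazawa's invariant is multiplicative for this connected sum and equals $1$ on $P_+$. The Montesinos involution in (b) reverses the Seifert fibers, and its mapping torus is the surgery on the $2$-twist spin of the branch knot. Miyazawa showed that this twist spin has the same degree as the branch knot, and Kang, Park and Taniguchi computed the latter. See also Kuhrman \cite{Kuh1} and \cite[Section 5]{Kuh2}.

\section{Constructing the Slice Disks}\label{construct}

The disks are built in three steps. We first find $2$-knots whose groups collapse when the meridian is given order four. We then hide them in a twist-spun knot. Finally, we tie the result into $\Sigma$ along a loop that is far from being a meridian.

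\subsection{Knots That Collapse at Order Four}

\begin{proposition}\label{unit}
For each $n\geq1$ there is a homology $S^1\times S^3$, denoted $U_n$, and a loop $w$ generating $H_1(U_n)$, such that:
\begin{itemize}
\item[(a)] $U_n$ is the mapping torus of a diffeomorphism of a homology $3$-sphere, and $\deg U_n=4n-1$;
\item[(b)] $\pi_1U_n/\ncl{w^4}\cong\Z/4$;
\item[(c)] surgery on $w\subset U_n$ gives $S^4$, for either framing;
\item[(d)] surgery on $w^2\subset U_n^{(2)}$ gives $S^4$, for either framing.
\end{itemize}
\end{proposition}

\begin{proof}
Realize the Borromean rings as the usual three ellipses $L_1,L_2,L_3$ in the coordinate planes. Let $\tau$ be the half-turn about the axis perpendicular to the plane of $L_1$. It rotates $L_1$ freely and is a strong inversion of $L_2$ and of $L_3$. Let $Y$ be the result of surgery with coefficients $(1,1,\frac1{2n})$. The involution $\tau$ extends over each surgery, and we let $U_n$ be its mapping torus on $Y$.

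The surgeries on $L_1$ and $L_2$ give $S^3$ and turn $L_3$ into a trefoil, on which $+1$ surgery yields the Poincar\'e sphere. So $Y=Y(2,3,12n-1)$ up to orientation. The involution is a strong inversion of this trefoil. A torus knot has only one strong inversion up to equivalence \cite{Sak}, and it reverses the Seifert fibers. Hence $\tau$ is the Montesinos involution of $Y$. Orienting $U_n$ as in Theorem \ref{quoted}(b), we obtain (a).

For the other parts, do the surgeries on $L_2$ and $L_3$ first. They give $S^3$ and turn $L_1$ into a twist knot $J$. It is a two-bridge knot of unknotting number one, and $Y=S^3_{+1}(J)$. Let $E$ be its exterior, with meridian $\mu$ and longitude $\lambda$, and let $M$ be the mapping torus of $\tau|_E$. The suspension flow has period two, so it defines a circle action on $M$. Let $h$ be the class of a full orbit. On $\partial E$ the involution is translation by $\lambda/2$. Therefore $\pi_1(\partial M)\cong\Z^3$ has a basis $\mu,\lambda,w$ with
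\[2w=\lambda+h.\]
This defines $w$, and $w$ generates $H_1(U_n)$. For a primitive class $v\in\pi_1(\partial M)$, write $M(v)$ for the filling by $T^2\times D^2$ that kills $v$. Then $U_n=M(\mu+\lambda)$.

In $\pi_1U_n$ the element $h$ is central, and $w^4=h^2\mu^{-2}$. So $\mu^2$ is central in $\pi_1U_n/\ncl{w^4}$. Since $J$ is two-bridge, $\pi_1E/\ncl{\mu^2}$ is dihedral. It follows that the image of $\pi_1E$ in $\pi_1U_n/\ncl{w^4}$ is solvable. This image is also a quotient of the perfect group $\pi_1Y$, so it is trivial. This proves (b).

Next, there is a $\tau$-invariant map $E\to S^1$ of degree one on $\mu$. To obtain it, integrate an invariant closed $1$-form representing the generator of $H^1(E)$. The result is invariant because $\tau$ has a fixed point in $E$. It defines a map $u\colon M\to S^1$ that is constant on orbits, has degree one on $\mu$, and has degree zero on $\lambda$, $h$ and $w$. The diffeomorphism $x\mapsto u(x)\cdot x$ of $M$ sends $\mu$ to $\mu+h$ and fixes $\lambda$ and $w$. Consequently
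\begin{equation}\label{gauge}
(U_n,w)\cong\big(M(\mu+\lambda+h),w\big)=\big(M(\mu+2w),w\big).
\end{equation}

The filling $M(\mu)$ is the mapping torus of an orientation-preserving diffeomorphism of $S^3$. So it is $S^1\times S^3$, and surgery on its generator $w$ gives $S^4$ for either framing. Performing this surgery inside $T^2\times D^2$, we write $S^4=M\cup P$. Here $P$ is the result of surgery on a primitive loop in $T^2\times D^2$. This manifold is the exterior of the unknotted torus in $S^4$, also known as the neighborhood of a Montesinos twin. The kernel $\Lambda$ of $H_1(\partial P)\to H_1(P)$ is spanned by $\mu$ and $w$.

By \cite[Theorem 5.3]{Mon}, a linear automorphism of $\partial P$ extends over $P$ if it preserves $\Lambda$ and the entries of its matrix on $\Lambda$ have even sum. The matrix is taken in the basis of meridians of the twin. In particular, an automorphism extends if it preserves $\Lambda$ and is the identity modulo $2$. This applies to $(\mu,\lambda,w)\mapsto(\mu+2w,\lambda,w)$. Regluing $P$ by this automorphism produces the surgery on $w\subset M(\mu+2w)$. That surgery is therefore $S^4$, and (c) follows from \eqref{gauge}.

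Finally, by \eqref{gauge}, $U_n^{(2)}$ is the filling of $S^1\times E$ along $\mu+\lambda+h$, where $h$ is the circle factor. In this filling $w^2=\lambda+h$ is homotopic to $\mu^{-1}$. This is the standard description of the surgery on a $(\pm1)$-twist $(\pm1)$-roll spin of $J$, with meridian $\mu$ \cite{Lit,Plo}. So the two surgeries on $w^2$ give $S^4$ and the Gluck twist on that $2$-knot. Naylor and Schwartz \cite{NS} proved that the Gluck twist on any twist-roll spin of a knot of unknotting number one is $S^4$. This proves (d).
\end{proof}

By (c), there is a $2$-knot $A_n\subset S^4$ with $X(A_n)=U_n$ and meridian $w$.

\subsection{Infecting Along Torsion}\label{torsion}

Let $G$ be the $2$-twist spin of the torus knot $T_{3,5}$. By Zeeman \cite{Zee}, $X(G)$ is the mapping torus of the covering involution on the Poincar\'e sphere $Y(2,3,5)$. Its meridian $g$ is the section through a fixed point. Hence
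\[\Pi:=\pi_1X(G)=F\rtimes\langle g\rangle,\]
where $F\cong SL_2(\mathbb F_5)$ has order $120$, and $g^2$ is central. The group $F$ has exactly one element of order two. It has fifteen cyclic subgroups of order four, and they are all conjugate. Fix one of them, $C=\langle c\rangle$.

Let $G_n$ be the infection of $G$ along $c$ by $A_n$, so that $X(G_n)=X(G)\#_{c=w}U_n$. Since $c^4=1$, Proposition \ref{unit}(b) gives $\pi_1X(G_n)=\Pi$. The image of $\pi_1U_n$ in this group is $C$.

\begin{proposition}\label{homeo}
There is a homeomorphism $E(G_n)\to E(G)$ that is the identity on the boundary.
\end{proposition}

\begin{proof}
The homology sphere $Y$ bounds a compact contractible topological $4$-manifold, and $\tau$ extends to a homeomorphism of that manifold \cite{FQ}. The mapping torus of the extension is a topological $5$-manifold $Z$ with boundary $U_n$. The inclusion $\nu(w)\to Z$ is a homotopy equivalence.

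Glue $Z$ to $E(G)\times[0,1]$ by identifying $\nu(w)$ with $\nu(c)\times\{1\}$ as in the infection. The result $Q$ is a cobordism rel boundary from $E(G)$ to $E(G_n)$. The inclusion $E(G)\to Q$ is a homotopy equivalence. It is simple, because its torsion comes from $\mathrm{Wh}(\Z)=0$.

The inclusion $E(G_n)\to Q$ is an isomorphism on $\pi_1$. By duality,
\[H_*(Q,E(G_n);\Z\Pi)\cong H^{5-*}(Q,E(G);\Z\Pi)=0.\]
So $Q$ is an $s$-cobordism. The group $\Pi$ is an extension of $\Z$ by a finite group, so $Q$ is topologically a product rel boundary by \cite[Theorem 7.1A]{FQ}.
\end{proof}

\subsection{The Disks}\label{disks}

For a slice disk $\Sigma$ of $K$, put $\Gamma=\pi_1W(\Sigma)$, with basepoint on the boundary. Let $H\subset\Gamma$ be the image of $\pi_1\partial W(\Sigma)$, which is also the image of the knot group. Let $m\in H$ be a meridian, and let $\ell\colon\Gamma\to\Z$ be the abelianization with $\ell(m)=1$. We use the same letters $H,m,\ell$ for other disk exteriors and for their doubles.

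\begin{lemma}\label{alex}
If $\Delta_K\neq1$, then $H$ is not cyclic.
\end{lemma}

\begin{proof}
If $H$ is cyclic, then the map $H_1(\partial W(\Sigma);\Q[t^{\pm1}])\to H_1(W(\Sigma);\Q[t^{\pm1}])$ is zero. Its kernel is its own annihilator under the nonsingular Blanchfield pairing \cite[Theorem 4.4]{COT}. So the rational Alexander module of $K$ vanishes, and $\Delta_K=1$.
\end{proof}

From now on, assume that $H$ is not cyclic. Then there is an element $a\in H$ with $a\neq1$ and $\ell(a)=0$. Let $\Sigma'$ be the infection of $\Sigma$ along $a$ by the spun trefoil. Its group is the amalgam
\[\Gamma'=\Gamma*_{\langle a\rangle}B.\]
Here $B$ is the trefoil group if $a$ has infinite order. If $a$ has order $k$, then $B$ is the trefoil group modulo the $k$th power of a meridian, and it surjects onto $SL_2(\Z/k)$. In both cases $B$ is nonabelian and is normally generated by $a$. Choose $b\in B\setminus\langle a\rangle$ and put
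\[\eta=mb.\]
Then $\ell(\eta)=1$. Moreover, $\eta$ is cyclically reduced of length two in the amalgam, so
\begin{equation}\label{hyperbolic}
\eta\text{ is not conjugate in }\Gamma'\text{ to an element of }\Gamma.
\end{equation}

Define $\Sigma_n$ to be the infection of $\Sigma'$ along $\eta$ by $G_n$. It is a smooth slice disk for $K$ in the standard $4$-ball. Its group is $\Gamma'*_{\eta=g}\Pi$.

\begin{corollary}\label{top}
The disks $\Sigma_n$ are all topologically isotopic rel boundary.
\end{corollary}

\begin{proof}
Proposition \ref{homeo} gives a homeomorphism $E(G_n)\to E(G_j)$ rel boundary. Extend it by the identity to a homeomorphism $(B^4,\Sigma_n)\to(B^4,\Sigma_j)$ that fixes $S^3$ pointwise. By the Alexander trick, this homeomorphism is isotopic to the identity rel $S^3$.
\end{proof}

\section{Calculating Invariants of the Disks}\label{calculate}

We make two calculations. The first shows that Khovanov homology does not see the construction of Section \ref{construct}. The second shows that the real degree of a finite cover does.

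\subsection{Calculations in Khovanov Homology}

The next result extends the invariance of $\kj$ under local knotting from \cite[Section 6]{SS}. For a related result about rim surgery, see Ren and Zhan \cite{RZ}.

\begin{proposition}\label{kh}
Infection along any loop by any $2$-knot preserves the relative Khovanov-Jacobsson class of an oriented surface in $B^4$. In particular, $\kj_{\Sigma_n}=\kj_\Sigma$.
\end{proposition}

\begin{proof}
The ball $B_\gamma$ meets the surface in $k\geq0$ parallel disks, which bound an unlink in $\partial B_\gamma$. Infection replaces them by $k$ other disjoint disks with the same boundary, and it changes nothing outside $B_\gamma$. Isotope $B_\gamma$ to a concentric ball. Both surfaces are then composites of a system of $k$ disks with one and the same cobordism from the unlink to the boundary link.

By Gujral and Levine \cite{GL}, the map induced by such a system of disks is determined up to sign by the maps of its individual components. By \cite[Section 4.2]{SS}, every disk bounding the unknot induces the standard map up to sign. So the two composites agree up to sign.
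\end{proof}

\subsection{Calculations in a Sixty-Fold Cover}

Proposition \ref{sum} applies only to odd loops. Our cover also contains copies of $U_n^{(2)}$ attached along even loops, and the following lemma disposes of them.

\begin{lemma}\label{even}
Let $\gamma$ be a loop in a $4$-manifold $N$. Any circle sum $N\#_{\gamma^2=w^2}U_n^{(2)}$ is also a circle sum $N\#_{\gamma=t}V$, where $V$ is a homology $S^1\times S^3$, the loop $t$ generates $H_1(V)$, and $\deg V=1$.
\end{lemma}

\begin{proof}
Move the loop $\gamma^2$ into $\nu(\gamma)$, and regard $\nu(\gamma)$ as the exterior of a generator $t$ in $S^1\times S^3$. This gives the required description with $V=(S^1\times S^3)\#_{t^2=w^2}U_n^{(2)}$. It remains to find $\deg V$.

Surgery on $t$ turns $S^1\times S^3$ into $S^4$, with an unknotted belt sphere $O$. The loop $t^2$ becomes a loop $\delta$ representing the square of a meridian of $O$. Replace $\nu(\delta)$ by $U_n^{(2)}\setminus\nu(w^2)$. By Proposition \ref{unit}(d), the ambient manifold is still $S^4$, whichever gluing is used. So $O$ becomes a $2$-knot $O'$ with $X(O')=V$. The branched double cover of $O'$ is obtained from $S^4$ by making the same replacement along the two lifts of $\delta$. It is therefore a homology sphere.

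Now $P_+\#O'$ is obtained from $P_+\#O=P_+$ by the same replacement along $\delta$. The complement of $P_+$ has fundamental group $\Z/2$, so $\delta$ is null-homotopic there. It can thus be isotoped into a small ball that misses $P_+$. Using Proposition \ref{unit}(d) again, we find that $(S^4,P_+\#O')\cong(S^4,P_+)$. Theorem \ref{quoted}(a) gives $\deg V=1$.
\end{proof}

Let $\Pi_0=C\times\langle g^2\rangle$. This subgroup has index $60$ in $\Pi$.

\begin{theorem}\label{cover}
Let $S$ be any $2$-knot, let $W=W(\Sigma_n\#S)$, and let $X$ be the double of $W$, oriented compatibly with $W$. There is a retraction $\rho\colon\pi_1X\to\Pi$ onto the group of $E(G_n)\subset W$ such that the $60$-fold cover $N\to X$ corresponding to $\rho^{-1}(\Pi_0)$ has these properties:
\begin{itemize}
\item[(a)] $b_1(N)=1$;
\item[(b)] $N$ has an acyclic real spin structure $\rr$ with $\deg(N,\rr)=(4n-1)^4\,r^{30}$ for some integer $r\geq1$;
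\item[(c)] the preimage of any loop in $\partial W$ with $\ell=\pm1$ consists of thirty odd loops, each covering it twice.
\end{itemize}
\end{theorem}

\begin{proof}
Replace the copy of $E(G_n)$ in the first half of $X$ by $\nu(\eta)$. The result is a homology $S^1\times S^3$, which we call $R$, and
\[X=R\#_{\eta=g}X(G_n).\]
Define $\rho$ to be the identity on $\Pi$ and to be $x\mapsto g^{\ell(x)}$ on $\pi_1R$.

The cover of $X(G)$ corresponding to $\Pi_0$ is $S^1\times(S^3/C)$, with $g^2$ as the circle factor. To describe $N$, we lift the loops $g$ and $c$ to this cover.

The element $g^2$ is central and lies in $\Pi_0$, while no conjugate of $g$ lies in $\Pi_0$. So $g$ lifts to thirty loops, each covering it twice and representing $g^2$.

The element $c$ fixes the coset $\Pi_0x$ exactly when $xcx^{-1}\in\Pi_0$, that is, when $x$ normalizes $C$. The normalizer of $C$ has index $15$ in $\Pi$, so there are $60/15=4$ such cosets. The element $c^2$ is central in $\Pi$ and lies in $\Pi_0$, so the other $56$ cosets form $28$ orbits of length two. Thus $c$ lifts to four loops representing $c^{\pm1}$ and twenty-eight loops representing $c^2$.

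It follows that $N$ is obtained from $S^1\times(S^3/C)$ by circle sums with
\begin{itemize}
\item thirty copies of $R^{(2)}$, along loops representing $g^2$;
\item four copies of $U_n$, along loops representing $c^{\pm1}$;
\item twenty-eight copies of $U_n^{(2)}$, along loops representing $c^2$.
\end{itemize}
Every summand carries the orientation lifted from $X$. By Lemma \ref{even}, we may regard the last group as circle sums along $c$ with manifolds of real degree one. None of these sums changes the rational homology, which proves (a).

Give $S^1\times(S^3/C)$ a real spin structure using the homomorphism $\chi\colon\Pi_0\to\Z/4$ with $\chi(c)=\chi(g^2)=1$. It is acyclic by the K\"unneth formula, since the circle factor is odd. Its degree is $1$ by positive scalar curvature. The loops $g^2$ and $c^{\pm1}$ are odd. Lemma \ref{unique} and Proposition \ref{sum} now give an acyclic real spin structure $\rr$ on $N$ with
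\[\deg(N,\rr)=(\deg U_n)^4\,\big(\deg R^{(2)}\big)^{30}.\]
This proves (b).

A loop in $\partial W$ with $\ell=\pm1$ lies in $R\setminus\nu(\eta)$. Its preimage has one component in each copy of $R^{(2)}$, and this component generates $H_1(R^{(2)};\Z/2)$. This proves (c).
\end{proof}

\section{Obstructing Equivalence Modulo Local Knotting}\label{obstruct}

We now show that no local knot can imitate the factor $(4n-1)^4$ in Theorem \ref{cover}. This needs an argument, since the local knot could be $G_n$ itself. We then deduce the main theorem and return to $9_{46}$.

\subsection{Local Knots in the Cover}

Let $X_j$ be the double of $W(\Sigma_j)$. Let $\mathcal N_j$ be the set of all numbers $\deg(N',\rr')$, where $N'$ is a connected $60$-fold cover of $X_j$ with either orientation and $\rr'$ is an acyclic real spin structure on $N'$. There are finitely many such covers, and each has finitely many real spin structures. So $\mathcal N_j$ is a finite set of positive integers.

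\begin{theorem}\label{obstruction}
Suppose that $W(\Sigma_n\#S)$ is diffeomorphic to $W(\Sigma_j\#S')$ for some $2$-knots $S,S'$. Then there are $d\in\mathcal N_j$ and integers $r,s\geq1$ with
\[(4n-1)^4\,r^{30}=d\,s^{30}.\]
\end{theorem}

\begin{proof}
Let $W$, $X$, $\rho$, $N$ and $\rr$ be as in Theorem \ref{cover}. Doubling the diffeomorphism gives a second description
\[X=X_j\#_{m'=t}T.\]
Here $m'\subset\partial W$ corresponds to a meridian of $\Sigma_j$, so $\ell(m')=\pm1$. The manifold $T$ is a homology $S^1\times S^3$ with generator $t$. It combines $X(S')$ and its mirror image, which are attached along parallel copies of $m'$. Thus
\begin{equation}\label{split}
\pi_1X=\pi_1X_j*_{\langle m'\rangle}\pi_1T.
\end{equation}
Loops in $\partial W$ can be pushed off $m'$ within $\partial W$, so $H\subset\pi_1X_j$. The elements $m,a,b,\eta$ and the subgroups $B,F,\Pi$ of $\pi_1X$ continue to refer to the construction of $\Sigma_n$.

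\smallskip
\emph{Step 1: $\Pi\subset\pi_1X_j$.} Let $\pi_1X$ act on the Bass-Serre tree of \eqref{split} \cite{Ser}, and let $v$ be the vertex with stabilizer $\pi_1X_j$. The edge stabilizers are the conjugates of $\langle m'\rangle$, and $\ell$ is injective on each of them.

The subgroup $B$ lies in $\ker\ell$, so it acts with trivial edge stabilizers. The stabilizer of $v$ in $B$ is therefore a free factor of $B$. It contains $a\in H$, which normally generates $B$, so it is all of $B$. Since $m\in H$ also fixes $v$, so does $\eta=mb$.

The finite group $F$ fixes a vertex $v'$. This vertex is unique because edge stabilizers are torsion-free. As $\eta=g$ normalizes $F$, it fixes $v'$. Suppose that $v'\neq v$. Then $\eta$ fixes an edge, so it is conjugate to a power of $m'\in H$. Map $\pi_1X$ to $\Gamma'$ by folding the double onto $W$ and then abelianizing the groups of $G_n$ and $S$. This map sends $H$ into $\Gamma$ and sends $\eta$ to $\eta$, which contradicts \eqref{hyperbolic}. So $v'=v$, and $\Pi=\langle F,\eta\rangle$ lies in $\pi_1X_j$.

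\smallskip
\emph{Step 2: the part of $N$ over $T$.} By Step 1, $\rho$ is surjective on $\pi_1X_j$. So the preimage of $X_j\setminus\nu(m')$ in $N$ is connected. It extends to a connected $60$-fold cover $N'$ of $X_j$. By Theorem \ref{cover}(c), the neck between $X_j$ and $T$ lifts to thirty necks. Each covers it twice and has an odd circle.

Suppose that some component of the preimage of $T\setminus\nu(t)$ meets two of these necks. Then either of the two is nonseparating in $N$. Its dual class in $H^1(N;\Q)$ is nonzero and vanishes on the circle of the neck. The pullback of $\ell$ does not vanish on that circle. This gives $b_1(N)\geq2$, contradicting Theorem \ref{cover}(a).

So each component meets exactly one neck, and is therefore the connected double cover of $T\setminus\nu(t)$. We conclude that $N$ is obtained from $N'$ by circle sums along odd loops with thirty copies of $T^{(2)}$. All thirty carry the orientation lifted from $X$.

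\smallskip
\emph{Step 3: comparing degrees.} By Proposition \ref{sum} and Lemma \ref{unique}, $\rr$ induces an acyclic real spin structure $\rr'$ on $N'$, and
\[\deg(N,\rr)=\deg(N',\rr')\,\big(\deg T^{(2)}\big)^{30}.\]
The result follows by comparing this with Theorem \ref{cover}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{alex}, the disks $\Sigma_n$ are defined under either hypothesis. There are infinitely many primes of the form $4n-1$. Choose $n_1<n_2<\cdots$ inductively so that $p_i=4n_i-1$ is a prime that is larger than every element of $\mathcal N_{n_1}\cup\dots\cup\mathcal N_{n_{i-1}}$. Put $D_i=\Sigma_{n_i}$.

Parts (a) and (c) are Corollary \ref{top} and Proposition \ref{kh}. Suppose that (b) fails for some $i>j$. Theorem \ref{obstruction} then gives $p_i^4r^{30}=ds^{30}$ with $d$ prime to $p_i$. The exponent of $p_i$ is $4$ modulo $30$ on the left and $0$ modulo $30$ on the right, a contradiction.
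\end{proof}

\subsection{Counting Slice Disks for $9_{46}$ and Other Knots}

The following consequences are immediate from Theorem \ref{main}.

\begin{corollary}
Let $K$ be a slice knot with $\Delta_K\neq1$. Then $\mathcal D(K)$ is infinite. Moreover, every value of $\kj$ on $\mathcal D(K)$ is taken on infinitely many classes that are represented by topologically isotopic disks.
\end{corollary}

\begin{corollary}
Each of the $2^k$ relative Khovanov-Jacobsson classes that were found for $\#_k(9_{46})$ in \cite{SS} is shared by an infinite family of exotic disks that are distinct modulo local knotting.
\end{corollary}

The theorem also reaches many knots with trivial Alexander polynomial.

\begin{corollary}
If $K$ bounds a ribbon disk whose group is not $\Z$, then $K$ bounds infinitely many exotic disks that are distinct modulo local knotting. This holds for $K=J\#{-J}$ whenever $J$ is nontrivial.
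\end{corollary}

\begin{proof}
The knot group surjects onto the group of a ribbon disk, so the given disk is not peripherally cyclic. The standard ribbon disk for $J\#{-J}$ has the group of $J$.
\end{proof}

\begin{remark}
The hypothesis on $\Sigma$ was needed only to arrange \eqref{hyperbolic}, which was used only to control local knots. For an arbitrary slice disk $\Sigma$, we may skip the first infection and take $\eta=m$. Corollary \ref{top} and Theorem \ref{cover} hold unchanged, so $\mathcal N_n$ contains a multiple of $4n-1$. The finite sets $\mathcal N_n$ are diffeomorphism invariants of the exteriors, so infinitely many of these exteriors are distinct. Thus every slice knot bounds infinitely many exotic disks. These particular disks are all local knottings of $\Sigma$, however, so they give just one element of $\mathcal D(K)$.
\end{remark}

\end{document}
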